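# The adiabatic and weak-field limits of the Hall conductance commute in a mobility gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** A voltage $\beta$ is switched on at rate $\varepsilon$ across a disordered two-dimensional Fermi gas whose Fermi energy lies in a mobility gap. De Roeck, Elgart and Fraas proved that the measured Hall conductance converges to Kubo's value along one curve $\varepsilon=e^{-\beta^{-p}}$. Under their hypotheses we prove convergence as $(\beta,\varepsilon)\to0$ with no relation between the parameters. For Anderson-type disorder we prove that the adiabatic limit equals Kubo's value exactly at every fixed small voltage. The main tool is an adiabatic theorem with no spectral hypothesis, obtained from an approximate commutator equation.

## 1. The problem and the results

Let $H$ be a random self-adjoint operator on $\ell^2(\mathbb Z^2)$ with $\|H\|\le M$ and $H(x,y)=0$ for $|x-y|>r$, where $|\cdot|$ is the maximum norm. The Fermi energy is $0$, and $P=1(H<0)$. Put
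$$\Lambda_j=1(x_j\ge0),\qquad H_\lambda=H+\lambda\Lambda_2,\qquad J=i[H,\Lambda_1]=i[H_\lambda,\Lambda_1].$$

Fix a real $g\in C^3(\mathbb R)$ with $g=0$ on $(-\infty,-1]$ and $g=1$ on $[0,\infty)$. Let $U(t,t')$ be the propagator of $H_{\lambda(t)}$, where $\lambda(t)=\beta g(\varepsilon t)$. Set $U_t=U(t,-1/\varepsilon)$ and $\rho_t=U_tPU_t^*$. The Hall current and the conductance measured over a time $T$ are
$$I(t)=\operatorname{tr}J(\rho_t-P),\qquad \sigma_T=\frac1{\beta T}\int_0^TI(t)\,dt,\qquad \sigma_0=\frac{I(0)}\beta .$$
Kubo's formula predicts the value
$$\sigma_H=-i\operatorname{tr}P\big[[P,\Lambda_1],[P,\Lambda_2]\big],$$
which is quantized in a mobility gap [BES, AG, EGS].

Kubo's calculation sends $\beta\to0$ first, whereas experiments have $\varepsilon\ll\beta$. The *problem of linear response*, as posed in [DEF, §§1.2–1.3], is to prove that the joint limit of $\sigma_{1/\varepsilon}$ for $\varepsilon\ll\beta\to0$ exists and equals $\sigma_H$. It is an instance of Simon's Problem 4B [Si].

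### Hypotheses

Write $H^\Theta$ for the restriction of $H$ to $\ell^2(\Theta)$, and fix $\Delta=[-a,a]$ with $a>0$.

**(H1)** $H^\Theta$ and $H^{\Theta'}$ are independent if $\operatorname{dist}(\Theta,\Theta')>r$.

**(H2)** For some $q\in(0,1)$, all $E\in\Delta$, all real $\mu\ne0$, and $\Theta$ any box or $\mathbb Z^2$,
$$\mathbb E\,|(H^\Theta-E-i\mu)^{-1}(x,y)|^q\le Ce^{-c|x-y|_\Theta}.$$
Here $|x-y|_\Theta=\min\{|x-y|,\operatorname{dist}(x,\partial\Theta)+\operatorname{dist}(y,\partial\Theta)\}$.

These are the hypotheses of [DEF, Theorem 1.1]. They allow edge states and assume no localization outside $\Delta$. See [ASFH] for criteria implying (H2). Our second theorem also uses a Wegner estimate.

**(H3)** For some $q'\in(0,1]$, all boxes $\Theta$, $E\in\Delta$, $\tau>0$ and $0\le\lambda\le1$,
$$\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}H_\lambda^\Theta)\le\tau\big)\le C|\Theta|\tau^{q'}.$$

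This holds for every Anderson-type model, meaning a deterministic (possibly magnetic) operator plus independent site potentials with uniformly bounded densities. Indeed, Wegner's bound does not depend on the deterministic part.

### Previous results

With a spectral gap, Kubo's formula is justified in [ASY, ES, BDF, T2]. With only a mobility gap, [BGKS] treats $\beta\to0$ at fixed $\varepsilon$, and [NK] treats $\beta=\varepsilon$ under complete localization. The review [HT] lists uniformity in the switching rate as completely open.

The best result I know is [DEF, Theorem 1.1]. Under (H1) and (H2) there is $p>0$ such that
$$\mathbb E|\sigma_{1/\varepsilon}-\sigma_H|\le e^{-\beta^{-p/2}}\qquad\text{provided }\ \varepsilon=e^{-\beta^{-p}}.$$
Its authors remark that the two orders of limits are not expected to coincide, and that some time averaging is likely to be needed.

### New results

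Throughout, $\eta=\beta+\varepsilon$ and $\kappa=q/8$.

**Theorem 1.** *Assume (H1) and (H2). There are $C,\eta_0>0$ such that, for all $\beta,\varepsilon>0$ with $\eta\le\eta_0$ and all $0\le T\le1/\varepsilon$,*
$$\mathbb E|\sigma_T-\sigma_H|\le C\beta^\kappa+C\,\frac{\eta^\kappa|\log\varepsilon|}{1+\eta T}.$$

**Theorem 2.** *If (H3) also holds, the term $C\beta^\kappa$ can be omitted.*

There are three consequences.

1. **The unrestricted joint limit exists.** Under (H1) and (H2),
$$\mathbb E|\sigma_{1/\varepsilon}-\sigma_H|\le C(\beta^\kappa+\varepsilon^\kappa|\log\varepsilon|).$$
This solves the problem above.
2. **Hall's law is exact at finite voltage.** Under (H1)–(H3), $\sigma_{1/\varepsilon}\to\sigma_H$ in $L^1(\mathbb P)$ as $\varepsilon\to0$, uniformly in small $\beta$. On the curve of [DEF] the error is $O(\beta^{-1-p}e^{-\beta^{-p}})$, which improves their rate. Without (H3), their rate on that curve remains better than ours.
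3. **Averaging is unnecessary in a wide regime.** Under (H1) and (H2), $\sigma_0\to\sigma_H$ in $L^1(\mathbb P)$ as $\beta,\varepsilon\to0$ with $\varepsilon\ge e^{-\beta^{-p}}$, for any $0<p<\kappa$.

As in [DEF], the setting is non-interacting fermions at zero temperature with a voltage step. A uniform electric field is not treated.

### Method

We start from the idea behind Schmid's gapless adiabatic theorem [Sch, §4], which builds on [AE, T1]. Kato's commutator equation is solved only approximately, and the remainders are controlled through a ladder of regularization scales.

That theorem needs a differentiable family of finite-rank spectral projections, which is not available here. We apply the idea to smoothed spectral cutoffs instead. The remainder is then not small, but it is bounded by the transition amplitude to the next lower cutoff. The resulting ladder of inequalities closes.

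Constants $C,c$ depend only on $g$, on the constants in the hypotheses, and on any fixed moment or decay exponents. We take $\eta_0$ small, in particular $\eta_0\le a/4$.

## 2. An adiabatic theorem with no spectral hypothesis

**Theorem 3.** *Let $H,V$ be bounded self-adjoint operators on a separable Hilbert space, with $\|V\|\le1$. Let $K_s=H+\beta g(s)V$, and let $i\varepsilon U'(s)=K_sU(s)$ with $U(-1)=1$. There is $C_g$, depending only on $g$, such that for $\nu\ge C_g\eta$,*
$$\|1(K_0\ge\nu)\,U(0)\,1(H\le0)\|\le C_g\,\beta\varepsilon\eta\,\nu^{-3}.$$
*The same bound holds for $1(K_0\le-\nu)\,U(0)\,1(H\ge0)$.*

**Proof.** The second bound follows from the first after complex conjugation and a change of sign of $H$ and $V$. Put
$$m(s,b)=\|1(K_s\ge b)\,U(s)\,1(H\le0)\|.$$

*Step 1: an approximate commutator equation.* Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Write $K=H+\lambda V$ and $\partial=\partial_\lambda$. For $b,\mu>0$ let
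$$F=\chi\Big(\frac{K-b-2\mu}\mu\Big),\qquad G=1-\chi\Big(\frac{K-b}\mu\Big).$$
Fourier inversion of $\chi'$ and the bound $\|\partial^je^{iuK}\|\le|u|^j$ give $\|\partial^jF\|+\|\partial^jG\|\le C\mu^{-j}$ for $j\le2$.

Since $FG=0$, the operator $Z_0=(\partial F)G=-F\,\partial G$ satisfies
$$Z=1(K\ge b+2\mu)\,Z\,1(K\le b+\mu).\tag{1}$$
We invert $i[K,\cdot]$ on such operators with a filter, as in [HW]. Choose a Schwartz function $\phi$ with $\int\phi=1$ and Fourier support in $(-1,1)$. Set
$$k(u)=\int_{-\infty}^u\phi-1(u>0),\qquad \mathcal I(Z)=\int k(\mu u)\,e^{iuK}Ze^{-iuK}\,du .$$
Integration by parts gives
$$i[K,\mathcal I(Z)]=Z-\mu\int\phi(\mu u)\,e^{iuK}Ze^{-iuK}\,du.$$
The last integral vanishes under (1). This follows from the spectral theorem for finite-rank $Z$, and by strong approximation in general.

The map $\mathcal I$ preserves (1). Hence $Z_1=\mathcal I(Z_0)$ and $Z_2=\mathcal I(Z_1)$ satisfy
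$$\partial F=i[K,Z_1]+(\partial F)(1-G),\qquad Z_1=i[K,Z_2].\tag{2}$$
Since $k$ decays rapidly, $\|\partial^jZ_n\|\le C\mu^{-1-n-j}$ for $j=0,1$.

*Step 2: the ladder.* Put $\lambda=\beta g(s)$ and $\tilde F=F-\varepsilon\beta g'Z_1+\varepsilon^2\beta g''Z_2$. By (2),
$$\partial_s\tilde F+\tfrac i\varepsilon[K_s,\tilde F]=\beta g'(\partial F)(1-G)-\varepsilon\beta^2g'^2\partial Z_1+\varepsilon^2\beta g'''Z_2+\varepsilon^2\beta^2g'g''\partial Z_2 .$$
Integrate the derivative of $U^*\tilde FU\,1(H\le0)$, an operator which vanishes at $s=-1$. Since $F=1$ on $\{K\ge b+3\mu\}$ and $1-G$ is supported in $\{K\ge b\}$, we obtain
$$m(s,b+3\mu)\le C\beta\varepsilon\Big(\frac{|g'(s)|}{\mu^2}+\frac\eta{\mu^3}+\frac{\eta^2}{\mu^4}\Big)+\frac{C_1\beta}\mu\int_{-1}^sm(s',b)\,ds'.\tag{3}$$

*Step 3: closing the ladder.* We use a weighted supremum, as in proofs of the Cauchy–Kovalevskaya theorem. Let $A=32C_1$ and assume $\nu\ge\max(4A\beta,\eta)$. Define
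$$S=\sup\big\{y^4\,m\big(s,\,y+A\beta(s+1)\big):\ -1\le s\le0,\ 0<y\le\nu\big\}.$$
This is finite because $m\le1$.

Apply (3) with $\mu=y/6$ and $b=y/2+A\beta(s+1)$. For $s'\le s$ we have $b=y'+A\beta(s'+1)$, where $y'=y/2+A\beta(s-s')\le\nu$. So the last term of (3) is at most
$$\frac{6C_1\beta}y\,S\int_0^\infty\Big(\frac y2+A\beta u\Big)^{-4}du=\frac{16C_1S}{Ay^4}=\frac S{2y^4}.$$
Thus $S\le C\beta\varepsilon\nu^2+S/2$. Taking $y=\nu/4$ gives $m(s,\nu/2)\le C\beta\varepsilon\nu^{-2}$ for all $s\in[-1,0]$.

Insert this into (3) with $s=0$, $b=\nu/2$ and $\mu=\nu/6$. Since $g'(0)=0$, the theorem follows. ∎

## 3. Localization and the current

For $K=H_\lambda$ let
$$Q_K(x,y)=\sup\{|h(K)(x,y)|:\ h\text{ Borel},\ |h|\le1_\Delta\}.$$
Call $K$ *localized* if $\mathbb E\,Q_K(x,y)\le Ce^{-c|x-y|^\zeta}$ for some $\zeta>0$ and, almost surely, its spectrum in $\Delta$ is pure point with finite multiplicities. The following is proved in Section 7.

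**Proposition 4.** *(a) Under (H1) and (H2), $H$ is localized with $\zeta=1$, and $\mathbb E\|1(|H|\le\nu)\delta_x\|^2\le C\nu^q$.*

*(b) If (H3) also holds, then $H_\lambda$ is localized, with uniform constants, for all small $\lambda\ge0$.*

### Trace calculus

Write $\langle x\rangle=1+|x|$, and $\|X\|_{L^p}=(\mathbb E\|X\|^p)^{1/p}$ for a random number or vector $X$. Let $\mathcal A$ consist of the random bounded operators $A$ with
$$\|A(x,y)\|_{L^p}\le C_{p,N}\langle x-y\rangle^{-N}\qquad\text{for all }p,N<\infty.$$
Define $\mathcal A_j$ in the same way, with an extra factor $\langle x_j\rangle^{-N}$ on the right. Hölder's inequality and Fubini's theorem give the following facts, with control of the constants $C_{p,N}$.

- $\mathcal A$ is a $*$-algebra, each $\mathcal A_j$ is a two-sided $*$-ideal, and $[\mathcal A,\Lambda_j]\subset\mathcal A_j$.
- Elements of $\mathcal A_1\cap\mathcal A_2$ satisfy $\mathbb E\sum_{x,y}|A(x,y)|<\infty$, so they are almost surely trace class.
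- The trace is cyclic on products in $\mathcal A$ containing a factor from $\mathcal A_1$ and a factor from $\mathcal A_2$.

For $A\in\mathcal A_1$ and $A'\in\mathcal A$ we also have
$$\operatorname{tr}A[\Lambda_2,A']=\operatorname{tr}[A,\Lambda_2]A',\tag{4}$$
because the difference $[\Lambda_2,AA']$ has zero diagonal.

Conjugation by $e^{\pm x_j}$ gives the usual propagation bounds, for some $v\ge1$:
$$|U(t,t')(x,y)|\le e^{v|t-t'|-|x-y|},\qquad |e^{iuH_\lambda}(x,y)|\le e^{v|u|-|x-y|}.\tag{5}$$
Together with unitarity, these show that $e^{iuH_\lambda}\in\mathcal A$ with constants polynomial in $u$.

Call $f$ a *smooth cutoff* if $f'\in C_c^\infty$, and write $f'(E)=\int\widehat{f'}(u)e^{iuE}du$. Then $f(H_\lambda)\in\mathcal A$. The derivative of $f$ at $K$ in the direction $A$ is
$$Df(K)[A]=\int\widehat{f'}(u)\int_0^1e^{i\alpha uK}Ae^{i(1-\alpha)uK}\,d\alpha\,du,\tag{6}$$
and it satisfies $[K,Df(K)[A]]=Df(K)\big[[K,A]\big]=[f(K),A]$.

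Let $\lambda_x$ be the number $\lambda\Lambda_2(x)$. The potential $\lambda\Lambda_2-\lambda_x$ is supported at distance at least $|x_2|$ from $x$. Duhamel's formula therefore gives, for smooth cutoffs $f$,
$$\big|\big(f(H_\lambda)-f(H+\lambda_x)\big)(y,x)\big|\le C_{f,N}\,\lambda\,\langle x-y\rangle^{-N}\langle x_2\rangle^{-N}.\tag{7}$$
The same holds for $f(E)=e^{iuE}$, with a constant polynomial in $u$.

If $K$ is localized, then $f(K)\in\mathcal A$ for every bounded Borel $f$ that is constant on each side of $\Delta$. Indeed, such an $f$ is a smooth cutoff plus a function supported in $\Delta$. In particular $P$ and $P_\pm^K=1(\pm K>a)$ belong to $\mathcal A$.

### A commutator equation for the current

The next lemma uses the time-averaged switch of [EGS]. Put $\Lambda^L=1(x_2\ge L)$.

**Lemma 5.** *Let $K=H_\lambda$ be localized. There is $B^K\in\mathcal A_1$, with bounds depending only on the localization constants, such that*
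$$\operatorname{tr}JZ=-i\operatorname{tr}B^K[K,Z]+\sum_\pm\operatorname{tr}JP^K_\pm ZP^K_\pm\qquad(Z\in\mathcal A_2).\tag{8}$$
*For every $L\ge0$ and every bounded Borel $f$ equal to $1$ below $\Delta$ and to $0$ above $\Delta$,*
$$i\operatorname{tr}B^H[\Lambda^L,f(H)]=\sigma_H.\tag{9}$$

**Proof.** Let $P_e$ be the eigenprojections of $K$. Dropping the superscript $K$, set
$$B=\Lambda_1-\sum_\pm P_\pm\Lambda_1P_\pm-\sum_{e\in\Delta}P_e\Lambda_1P_e .$$
With $W_u=e^{iuK}1_\Delta(K)$ we have, as a weak limit,
$$B=-\sum_\pm[P_\pm,\Lambda_1]P_\pm-\lim_{\tau\to\infty}\frac1\tau\int_0^\tau[W_u,\Lambda_1]W_u^*\,du.$$
The $W_u$ are uniformly bounded in $\mathcal A$, so Fatou's lemma gives $B\in\mathcal A_1$. Moreover $J=i[K,B]+\sum_\pm P_\pm JP_\pm$, and (8) follows by cyclicity.

Now let $K=H$. Then $[f(H),B]=[f(H),\Lambda_1]$, which has zero diagonal. Since $\Lambda_2-\Lambda^L$ is diagonal and lies in $\mathcal A_2$, cyclicity shows that the left side of (9) is independent of $L$. By (4) it equals $i\operatorname{tr}[B,\Lambda_2]f(H)$.

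For $e\in\Delta$,
$$P_e[B,\Lambda_2]P_e=-[P_e\Lambda_1P_e,P_e\Lambda_2P_e].$$
This has trace zero because $P_e$ has finite rank. So we may replace $f(H)$ by $P$.

Finally, $[\Lambda_2,P]$ is off-diagonal with respect to $P$, and $B$ has the same off-diagonal part as $\Lambda_1$. With $P^\perp=1-P$ this gives
$$i\operatorname{tr}B[\Lambda_2,P]=i\operatorname{tr}\big(P\Lambda_1P^\perp\Lambda_2P-P\Lambda_2P^\perp\Lambda_1P\big)=\sigma_H.\qquad∎$$

## 4. Bounds on the driven state

In Sections 4–6, $K=H_\beta$ and $0\le t\le1/\varepsilon$. Write $D=D_t=\rho_t-P$, $\rho^+=\rho_t$ and $\rho^-=1-\rho_t$. Differentiating $U_t^*PU_t$ gives
$$D=-i\int_{-1/\varepsilon}^t\lambda(t')\,U(t,t')[\Lambda_2,P]U(t,t')^*\,dt'.\tag{10}$$
The equation of motion reads
$$\dot\rho_t=-i[K,D]-i\beta[\Lambda_2,P].\tag{11}$$
Thus $D,\dot\rho_t\in\mathcal A_2$, and $I(t)$ is well defined.

The evolution after time $0$ commutes with $K$. So Theorem 3 yields
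$$\|\rho^\pm\,1(\pm K\ge\nu)\|\le C\beta\varepsilon\eta\,\nu^{-3}\qquad(\nu\ge C_g\eta).\tag{12}$$

Fix smooth cutoffs $0\le\varphi_\pm\le1$ with $\varphi_\pm(E)=0$ for $\pm E\le a/2$ and $\varphi_\pm(E)=1$ for $\pm E\ge a$. Let $\ell_0=16v/\varepsilon$ and
$$w(n)=\begin{cases}\varepsilon\eta,&|n|\le\ell_0,\\ \langle n\rangle^{-3},&|n|>\ell_0.\end{cases}$$

**Lemma 6.** *Assume (H1) and (H2), and let $Z$ be $\eta D_t$ or $\dot\rho_t$. Then:*

*(a) $\|\rho^\pm\varphi_\pm(K)\delta_x\|_{L^4}\le C\beta w(x_2)$ and $\|\rho^\pm\varphi_\pm(H)\delta_x\|_{L^4}\le C\beta\big(w(x_2)+\langle x_2\rangle^{-3}\big)$.*

*(b) $\|Z\delta_x\|_{L^2}\le C\beta\big(\varepsilon\eta\,1(|x_2|\le2\ell_0)+\langle x_2\rangle^{-3}+\varepsilon^{-1}e^{-c|x_2|}\big)$.*

*(c) $\|Z\delta_x\|_{L^2}\le C\beta\eta^{2\kappa}$.*

**Proof.** (a) Let $b\in\{0,\beta\}$. By (12) with $\nu=a/4$,
$$\|\rho^\pm\varphi_\pm(K-b)\|\le C\beta\varepsilon\eta.$$
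Together with (7), this proves both bounds for $|x_2|\le\ell_0$.

Now let $|x_2|>\ell_0$ and $A=\varphi_\pm(H+b)$. Then $\rho^\pm A=\pm DA$. Since $|t-t'|\le2/\varepsilon$ in (10), the bound (5) shows that $\psi=U(t,t')^*A\delta_x$ satisfies $|\psi(y)|\le C_N\langle x-y\rangle^{-N}$ whenever $|y-x|>|x_2|/2$. Hence
$$\|[\Lambda_2,P]\psi\|\le C\langle x_2\rangle^{-4}+\sum_{|y-x|\le|x_2|/2}\|[\Lambda_2,P]\delta_y\|.$$
The right side has $L^4$ norm at most $C\langle x_2\rangle^{-4}$, because $[\Lambda_2,P]\in\mathcal A_2$. By (10),
$$\|DA\delta_x\|_{L^4}\le C\beta\varepsilon^{-1}\langle x_2\rangle^{-4}\le C\beta\langle x_2\rangle^{-3}.$$
Another use of (7) finishes (a).

(b) Let $\varphi_0=1-\varphi_+-\varphi_-$, which is supported in $\Delta$. Let $U^0_t$ be the propagator from time $-1/\varepsilon$ of $H+\lambda(t)\Lambda_2(x)$. The shift is a scalar, so $U_t^0$ is a function of $H$. For $|h|\le1_\Delta$, Duhamel's formula gives
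$$\|(U_t-U_t^0)^*h(H)\delta_x\|\le\frac{C\beta}\varepsilon\sum_{|y-x|\ge|x_2|}Q_H(y,x).$$
We have $U_t^*D=[P,(U_t-U^0_t)^*]$. Taking $h=\varphi_0$ and $h=\varphi_01_{(-\infty,0)}$, we get
$$\|D\varphi_0(H)\delta_x\|_{L^2}\le C\beta\varepsilon^{-1}e^{-c|x_2|}.$$
Adding (a) gives (b) for $D$ itself, with $\ell_0$ in place of $2\ell_0$. The bound for $\dot\rho_t$ follows from (11), since $K$ has finite range.

(c) We first show $\|Z\|\le C\beta$. By (10),
$$\|D\|\le\min(1,C\beta/\varepsilon)\le C\beta/\eta.$$
Also $\frac d{dt}U_t^*H_{\lambda(t)}U_t=\dot\lambda\,U_t^*\Lambda_2U_t$, so $\|U_t^*KU_t-H\|\le C\beta$. Therefore
$$\|\dot\rho_t\|=\|[U_t^*KU_t,P]\|\le C\beta.$$

Let $\nu=\eta^{1/2}$ and $f_\pm(E)=\varphi_\pm(aE/(2\nu))$. Then (6) and (12) give
$$\|f_\pm(K)-f_\pm(H)\|\le C\beta/\nu,\qquad\|\rho^\pm f_\pm(K)\|\le C\beta\nu.$$
Now use the identities
$$D\,f_\pm(H)=\pm\rho^\pm f_\pm(H),\qquad\dot\rho_t\,f_\pm(K)=\mp i[K,\rho^\pm f_\pm(K)].$$
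For both choices of $Z$ they give $\|Zf_\pm(H)\|\le C\beta\nu$. Thus
$$\|Z\delta_x\|\le C\beta\big(\nu+\|1(|H|\le2\nu)\delta_x\|\big).$$
Proposition 4(a) gives (c), since $\nu^{q/2}=\eta^{2\kappa}$. ∎

For $K'\in\{H,K\}$ define
$$R^{K'}(\rho)=\operatorname{tr}J\big(P_+^{K'}\rho P_+^{K'}-P_-^{K'}(1-\rho)P_-^{K'}\big).$$

**Lemma 7.** *Assume (H1) and (H2). For time-independent $A\in\mathcal A_1$,*
$$\mathbb E\Big|\frac1T\int_0^T\operatorname{tr}A\dot\rho_t\,dt\Big|\le C\beta\,\frac{\eta^\kappa|\log\varepsilon|}{1+\eta T}.\tag{13}$$
*Here $C$ also depends on the $\mathcal A_1$ bounds of $A$, and for $T=0$ the average means the value at $t=0$. Moreover $\mathbb E|R^H(\rho_t)|\le C\beta^2$. If (H3) holds, then $\mathbb E|R^K(\rho_t)|\le C\beta^2\varepsilon$.*

**Proof.** For $Z$ as in Lemma 6,
$$\mathbb E|\operatorname{tr}AZ|\le\sum_x\|A^*\delta_x\|_{L^2}\|Z\delta_x\|_{L^2}\le C\sum_x\langle x_1\rangle^{-2}\|Z\delta_x\|_{L^2}.$$
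Let $\ell=\eta^{-\kappa}|\log\varepsilon|$. Use Lemma 6(c) for $|x_2|\le\ell$ and Lemma 6(b) elsewhere. The sum is at most
$$C\beta\big(\ell\eta^{2\kappa}+\eta+\ell^{-2}+\varepsilon^{-1}e^{-c\ell}\big)\le C\beta\eta^\kappa|\log\varepsilon|.$$
If $\eta T\le1$, apply this to $Z=\dot\rho_t$. Otherwise use $\int_0^T\operatorname{tr}A\dot\rho_t\,dt=\operatorname{tr}A(D_T-D_0)$ and apply it to $Z=\eta D_t$. This proves (13).

Next, $\rho^\pm$ are projections, and $J(x,y)=0$ unless $|x_1|,|y_1|,|x-y|\le r$. Hence
$$|R^{K'}(\rho_t)|\le C\sum_\pm\sum_{|x_1|\le r}\|\rho^\pm P^{K'}_\pm\delta_x\|^2.$$
Expand
$$\rho^\pm P_\pm^{K'}\delta_x=\sum_yP^{K'}_\pm(y,x)\,\rho^\pm\varphi_\pm(K')\delta_y.$$
Apply Hölder's inequality, Lemma 6(a) and Young's convolution inequality. Since $\sum_nw(n)^2\le C\varepsilon$, both bounds follow. ∎

## 5. Proof of Theorem 1

By (11),
$$-i[H,D]=\dot\rho_t+i\beta[\Lambda_2,P]+i\beta[\Lambda_2,D].$$
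Apply (8) for the unperturbed operator $H$, with $Z=D$. Using (9) and (4), we get the exact identity
$$I(t)=\beta\sigma_H+\operatorname{tr}B^H\dot\rho_t+i\beta\operatorname{tr}[B^H,\Lambda_2]D+R^H(\rho_t).$$
Since $[B^H,\Lambda_2]\in\mathcal A_1\cap\mathcal A_2$, Lemma 6(c) bounds the third term in $L^1$ by
$$C\beta^2\eta^{2\kappa-1}\le C\beta^{1+\kappa}.$$
Average over $[0,T]$, divide by $\beta$, and apply Lemma 7. ∎

## 6. Proof of Theorem 2

Now $K=H_\beta$ is localized by Proposition 4(b). By (7), every smooth cutoff $\varphi$ satisfies
$$\varphi(K)\equiv\varphi(H)(1-\Lambda_2)+\varphi(H+\beta)\Lambda_2\pmod{\mathcal A_2}.\tag{14}$$
Taking $\varphi=\varphi_\pm$ shows that
$$1(H<0)P_+^K\in\mathcal A_2,\qquad1(H>-a/4)P_-^K\in\mathcal A_2.\tag{15}$$
So for bounded Borel $f$ with $f=1$ on $(-\infty,-a/4]$ and $f=0$ on $[0,\infty)$, we may define
$$\Phi(f)=i\beta\operatorname{tr}B^K[\Lambda_2,f(H)]-R^K(f(H)).$$

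Let $f_0=1_{(-\infty,0)}$. Equation (8) for $K$, together with (11), gives
$$I(t)=\Phi(f_0)+\operatorname{tr}B^K\dot\rho_t+R^K(\rho_t).$$
Since $1+\eta T\le2\eta/\varepsilon$, the bound $C\beta^2\varepsilon$ on the last term is dominated by the right side of (13). Theorem 2 therefore follows from Lemma 7 and the next identity, which does not involve the switching.

**Lemma 8.** *Almost surely, $\Phi(f_0)=\beta\sigma_H$.*

**Proof.** *Step 1: reduction to smooth $f$.* Let $S=1(-a/4<H<0)$. Then $\Phi(f)-\Phi(f_0)=\operatorname{tr}X(f(H)-P)$, where
$$X=i\beta[B^K,\Lambda_2]-\sum_\pm SP_\pm^KJP_\pm^KS.$$
By (15), $X$ is trace class. We can approximate $f_0$ pointwise and boundedly by admissible smooth cutoffs. So it suffices to prove $\Phi(f)=\beta\sigma_H$ for each such cutoff $f$.

*Step 2: $\Phi(f)$ as a current.* Let $h=f(\cdot-\beta)-f$, which is supported in $[-a/4,a/4]$. Choose a smooth $\psi$ equal to $1$ there and supported in $[-a/2,a/2]$. For $\tau,L\ge1$ and $K'\in\{K,H+\beta\}$ put
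$$Y(K')=\frac1\tau\int_0^\tau h(K')\,e^{iuK'}\Lambda^Le^{-iuK'}\,\psi(K')\,du .$$
Then
$$i\tau[K',Y(K')]=\big[h(K')e^{iuK'},\Lambda^L\big]\,e^{-iuK'}\psi(K')\Big|_{u=0}^{u=\tau}.$$
By localization, the right side satisfies the $\mathcal A_2$ bounds with $x_2$ replaced by $x_2-L$, uniformly in $\tau$ and $L$. Consequently, for $B\in\mathcal A_1$,
$$\mathbb E\,\big|\operatorname{tr}B[K',Y(K')]\big|\le C_{B,f}/\tau\qquad\text{uniformly in }L.\tag{16}$$
Below, $O(1/\tau)$ is meant in this sense.

Set $Z=f(K)-f(H)+Y(K)$. By (14),
$$Y(K)\equiv h(H+\beta)\Lambda_2\equiv f(H)-f(K)\pmod{\mathcal A_2},$$
so $Z\in\mathcal A_2$. Also $P_\pm^KY(K)=0$. Equation (8) for $K$ and (16) give
$$\operatorname{tr}JZ=\Phi(f)+O(1/\tau).\tag{17}$$

*Step 3: moving the step to height $L$.* We have
$$f(K)-f(H)=\int_0^\beta Df(H_\lambda)[\Lambda_2]\,d\lambda.$$
For the strip $\chi=\Lambda_2-\Lambda^L\in\mathcal A_2$, formula (6) and cyclicity give
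$$\operatorname{tr}\big(J\,Df(H_\lambda)[\chi]\big)=\operatorname{tr}\big(Df(H_\lambda)[J]\,\chi\big)=i\operatorname{tr}\big([f(H_\lambda),\Lambda_1]\chi\big)=0,$$
because the last operator has zero diagonal. Hence $\operatorname{tr}JZ=\operatorname{tr}JZ'$, where
$$Z'=\int_0^\beta Df(H_\lambda)[\Lambda^L]\,d\lambda+Y(K)\in\mathcal A_2.$$
Compare this with
$$Z''=\int_0^\beta Df(H+\lambda)[\Lambda^L]\,d\lambda+Y(H+\beta).$$
By (7), the operator $(e^{iuH_\lambda}-e^{iu(H+\lambda)})\Lambda^L$ and its adjoint are $O(1/L)$ in $\mathcal A_2$, with constants polynomial in $u$. The same holds with smooth cutoffs in place of the exponentials. Using (6) and the definition of $Y$, we conclude that $Z''\in\mathcal A_2$ and
$$\mathbb E\,|\operatorname{tr}J(Z-Z'')|\le C_{f,\tau}/L.\tag{18}$$

*Step 4: evaluating $\operatorname{tr}JZ''$.* The function $f(\cdot+\lambda)$ is constant near the spectrum of $H$ restricted to $\operatorname{ran}P_\pm^H$, and $h(H+\beta)P^H_\pm=0$. Thus $P_\pm^HZ''P_\pm^H=0$. Equation (8) for $H$, with (16) and (9), gives
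$$\operatorname{tr}JZ''=\int_0^\beta i\operatorname{tr}B^H[\Lambda^L,f(H+\lambda)]\,d\lambda+O(1/\tau)=\beta\sigma_H+O(1/\tau).$$
Combine this with (17) and (18). Let $L\to\infty$, and then $\tau\to\infty$. ∎

## 7. Proof of Proposition 4

The arguments here adapt known ones: the two-box method of [ETV, Ch] and fixed-energy multiscale analysis, which goes back to [FS]. We include them because (H1) and (H2) assume no particular form of the disorder, and the law of $H_\lambda$ is not translation invariant.

Let $K=H_\lambda$, let $\Theta$ be the box of radius $L\ge3r$ centred at $u$, and let $G^\Theta=(K^\Theta-E)^{-1}$. Then
$$(K-E)G^\Theta\delta_u=\delta_u+\xi(E),\qquad\xi(E)=1_{\Theta^c}KG^\Theta\delta_u.\tag{19}$$
The vector $\xi$ is supported in $\{L<|y-u|\le L+r\}$. Put $\gamma_L(u,E)=\|\xi(E)\|$, with value $\infty$ on $\operatorname{spec}K^\Theta$. Then $\sum_y|\xi_y|\le CL\gamma_L$. By (H1), the functions $\gamma_L(x,\cdot)$ and $\gamma_L(y,\cdot)$ are independent if $|x-y|>3L$.

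**Step 1: from fixed energy to localization.** Suppose that
$$\mathbb P(\gamma_L(u,E)\ge\tau)\le\pi\qquad\text{for all }u\text{ and all }E\in\Delta.\tag{20}$$
Off the spectrum of $K^\Theta$, the function $\gamma_L^2$ is rational in $E$ of degree at most $CL^2$. So $S_u=\{E\in\Delta:\gamma_L(u,E)\ge\tau\}$ is a union of at most $CL^2$ closed, possibly degenerate, intervals.

Let $|x-y|>3L$. If $S_x$ meets $S_y$, one of them contains an endpoint of the other. By independence,
$$\mathbb P(S_x\cap S_y\ne\emptyset)\le CL^2\pi.$$

Let $S\subset\Delta\setminus S_u$ be compact. Apply to (19) the linear map
$$\sum_z\alpha_z(E)\delta_z\ \longmapsto\ \sum_z(1_S\alpha_z)(K)\delta_z,$$
defined on finite sums with coefficients continuous on $S$. It annihilates the left side of (19), since functions of $K$ commute with $K$. So
$$1_S(K)\delta_u=-\sum_z(1_S\xi_z)(K)\delta_z.$$
Exhausting $\Delta\setminus S_u$ by compact sets gives $\|1_{\Delta\setminus S_u}(K)\delta_u\|\le CL\tau$.

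When $S_x\cap S_y=\emptyset$, it follows that both $Q_K(x,y)$ and
$$\tilde Q(x,y)=\sup_{e\in\Delta}\|P_e\delta_x\|\,\|P_e\delta_y\|$$
are at most $CL\tau$. Both are always at most $1$. Hence
$$\mathbb E\,Q_K(x,y)+\mathbb E\,\tilde Q(x,y)\le CL^2(\tau+\pi).$$

Suppose now that (20) holds with $\tau,\pi\le Ce^{-cL^\zeta}$ along a geometric sequence of scales $L$. Then $\mathbb E\,Q_K$ has the required decay. Moreover $Q_K(x,\cdot)$ and $\tilde Q(x,\cdot)$ are almost surely summable for every $x$.

Summability of $Q_K$ gives pure point spectrum in $\Delta$, by the RAGE theorem. Summability of $\tilde Q$ gives $\operatorname{tr}P_e=\sum_y\|P_e\delta_y\|^2<\infty$, on choosing $x$ with $P_e\delta_x\ne0$. Thus $K$ is localized.

**Step 2: part (a).** By (H2) and Fatou's lemma, a fixed $E\in\Delta$ is almost surely not an eigenvalue of $H^\Theta$, and $\mathbb E\,\gamma_L^q\le CLe^{-cL}$. Markov's inequality gives $c_1>0$ such that, for $\lambda=0$,
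$$\mathbb P\big(\gamma_L(u,E)\ge e^{-c_1L}\big)\le Ce^{-c_1L}.\tag{21}$$
So Step 1 applies with $\zeta=1$. Also
$$\|1(|H|\le\nu)\delta_x\|^2\le\min\big(1,\,2\nu|(H-i\nu)^{-1}(x,x)|\big).$$
Since $\min(1,z)\le z^q$, (H2) gives the remaining assertion of (a).

**Step 3: part (b).** Fix $L_0$ large, and set
$$L_k=100^kL_0,\qquad\tau_k=\exp\big(-\tfrac12c_1L_0(3/2)^k\big).$$
For $0\le\lambda\le\tau_0^4$ we prove (20) by induction on $k$, with $L=L_k$, $\tau=\tau_k$ and $\pi=\tau_k^{q'/2}$. Step 1 then gives (b), with $\zeta=\log(3/2)/\log100$.

Let $k=0$. By (21) and (H3), outside an event of probability $CL_0^2\tau_0^{q'}\le\tau_0^{q'/2}$, the unperturbed $\gamma_{L_0}$ is below $\tau_0^2$ and the box resolvents of $H$ and $H_\lambda$ have norm at most $1/\tau_0$. The resolvent identity then bounds the perturbed $\gamma_{L_0}$ by
$$\tau_0^2+M\lambda\tau_0^{-2}<\tau_0.$$

For the inductive step write $L=L_k$ and $\tau=\tau_k$, and call $z$ *good* if $\gamma_L(z,E)<\tau$. By independence and (H3), the following hold outside an event of probability $CL^4\tau^{q'}\le\tau_{k+1}^{q'/2}$.

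- For some $R\in\{20L,50L\}$, every site $z$ with $\big||z-u|-R\big|\le10L$ is good.
- The resolvents of the boxes of radii $20L$, $50L$ and $100L$ centred at $u$ have norm at most $1/\tau$.

Let $\Theta'$ be the largest of these boxes, and put
$$\Gamma(z)=\|1_{\Theta'^c}KG^{\Theta'}\delta_z\|\le M/\tau.$$
For a box $\Theta$ centred at $z$ with $\operatorname{dist}(\Theta,\Theta'^c)>r$, equation (19) gives $G^{\Theta'}\delta_z=G^\Theta\delta_z-G^{\Theta'}\xi$. Hence
$$\Gamma(z)\le\sum_y|\xi_y|\,\Gamma(y).$$
Apply this once at $u$ with the box of radius $R$, and then five times with boxes of radius $L$. The centres of those five boxes lie in the good annulus. We obtain
$$\gamma_{100L}(u,E)=\Gamma(u)\le\frac{CL}\tau\,(CL\tau)^5\,\frac M\tau<\tau^{3/2}=\tau_{k+1}.$$
All the numerical inequalities above hold for every $k$ once $L_0$ is large. This completes the induction. ∎
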